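# The universal jump at the inverse-square borderline: SPDEs on the whole line and the Ising chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a stochastic reaction–diffusion equation on the line with a quartic double-well potential and a nonlocal diffusion whose kernel decays like $\alpha|\xi|^{-2}$. We prove that it has a phase transition, at which the spontaneous magnetization jumps from $0$ to exactly $(2\alpha)^{-1/2}$, whatever the local part of the model. The same proof gives the exact jump for the one-dimensional Ising model with inverse-square interaction. This is the Kosterlitz–Thouless relation predicted around 1970, of which one inequality was known. The main tool is a finite-size criterion for long-range order, obtained from the Lee–Yang theorem. It follows that, at the transition, the equation has two reversible measures whose correlations decay more slowly than any power.

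## 1 Introduction

### 1.1 Motivations and setting

We study the equation

$$\partial_t\varphi=-H^\beta\varphi-g\varphi^3+\theta\varphi+\sqrt2\,\dot W\qquad\text{on }\mathbb R_+\times\mathbb R,\tag{1.1}$$

where $\dot W$ is a space-time white noise, $g>0$ is fixed, $\theta\in\mathbb R$ plays the role of an inverse temperature, and

$$H^\beta f(\xi)=-\beta_0f''(\xi)+\frac12\int_{\mathbb R}\big[2f(\xi)-f(\xi+z)-f(\xi-z)\big]\bar\beta(z)\,\mathrm dz .$$

We assume the following.

- **(A1)** $\beta_0>0$, and $\bar\beta$ satisfies hypothesis (H0) of [BDV]. In particular $\bar\beta(z)$ is a mixture of the exponentials $e^{-u|z|}$.
- **(A2)** $z^2\bar\beta(z)$ is bounded, and it converges to some $\alpha>0$ as $|z|\to\infty$.

Bignamini, De Vecchi and Villanueva Mariz [BDV] identified the reversible measures of such equations with the solutions of the Dobrushin–Lanford–Ruelle (DLR) equations. For the kernels $\beta_1(\lambda+|z|)^{-1-2s}$, extending [OS], they proved uniqueness when $s>\frac12$. They proved non-uniqueness for suitable double wells when $s<\frac12$, and when $s=\frac12$ and $\lambda>0$. They left open the operator

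$$H^\beta=-\beta_0\Delta+\beta_1(-\Delta)^{1/2},\tag{1.2}$$

which satisfies (A1) and (A2) with $\alpha=\beta_1/\pi$. It describes, in imaginary time, a quantum particle subject to ohmic friction [CL].

On the borderline $s=\frac12$ one expects much more than non-uniqueness. For the Ising chain, Thouless [Th] argued that the magnetization is discontinuous. The renormalization group analysis of Anderson, Yuval and Hamann [AYH, AY], and later of Kosterlitz [Ko], predicts that the size of the jump depends only on the tail of the interaction. Our purpose is to prove this prediction.

Let $\mathbb T_L=\mathbb R/L\mathbb Z$, and let $\mu_{\rm free}$ be the centered Gaussian measure on $C(\mathbb T_L)$ with covariance $(H^\beta+1)^{-1}$. The Gibbs measure of (1.1) on $\mathbb T_L$ in an external field $h\ge0$ is

$$\nu_{L,h}(\mathrm d\varphi)\propto\exp\Big(-\int_{\mathbb T_L}\Big[\frac g4\varphi^4-\frac{\theta+1}2\varphi^2-h\varphi\Big]\Big)\,\mu_{\rm free}(\mathrm d\varphi).$$

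We denote by $M_L(\theta,h)$ the mean of $\varphi(0)$. With $L$ running through the powers of two, the spontaneous magnetization and the critical point are

$$M^*(\theta):=\lim_{h\downarrow0}\limsup_{L\to\infty}M_L(\theta,h),\qquad\theta_c:=\inf\{\theta:M^*(\theta)>0\}.\tag{1.3}$$

**Theorem 1.1.** *Assume (A1) and (A2). Then $0<\theta_c<\infty$ and*

$$2\alpha\,M^*(\theta_c)^2=1 .$$

*For every $\theta\ge\theta_c$, equation (1.1) has two translation invariant reversible measures $\nu^+$ and $\nu^-$, which solve the DLR equations. Under $\nu^\pm$, the spatial average of $\varphi$ is almost surely $\pm M^*(\theta)$.*

For (1.2) the jump is therefore $\sqrt{\pi/(2\beta_1)}$, for all $\beta_0$ and $g$.

The second model is the Ising chain on $\mathbb Z$ with formal weight $\exp\big(\theta\sum_{x<y}J(y-x)\sigma_x\sigma_y+h\sum_x\sigma_x\big)$. We define $M_L$ using periodized couplings. Then (1.3) gives the usual spontaneous magnetization and inverse critical temperature.

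**Theorem 1.2.** *Let $J(x)>0$ for all $x\ge1$, with $x^2J(x)\to1$. Then*

$$2\theta_c\,M^*(\theta_c)^2=1 .$$

For the Ising chain, the existence of the transition is due to Fröhlich and Spencer [FS]. Aizenman, Chayes, Chayes and Newman [ACCN], building on [AN], proved that $M^*(\theta)>0$ implies $2\theta M^*(\theta)^2\ge1$. Imbrie and Newman [IN], extending [NS], showed that $2\theta_c\to1$ when $J(1)\to\infty$, so that equality holds in that limit. Shorter proofs of several of these results are in [DGT].

At a fixed interaction the equality is often called the Imbrie–Newman conjecture, and it is supported by simulations [LM]. We know of no earlier proof for any such $J$. A counterpart for hierarchical percolation is due to Bäumler and Hutchcroft (preprint, 2025).

The exact value of the jump has consequences for the dynamics.

**Corollary 1.3.** *In the setting of Theorem 1.1, at $\theta=\theta_c$,*

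$$\operatorname{Var}_{\nu^+}\Big(\frac1n\int_0^n\varphi\Big)=n^{-o(1)}\qquad\text{as }n\to\infty .$$

*Moreover, there is $\theta_1>\theta_c$ such that, for $\theta\in[\theta_c,\theta_1)$, the susceptibility of $\nu^+$ is infinite. For these $\theta$, the measure $\nu^+$ satisfies no Poincaré inequality, and hence no logarithmic Sobolev inequality, for the Dirichlet form $\int\|\delta_\varphi F\|_{L^2}^2\,\mathrm d\nu^+$ of (1.1).*

This is the intermediate phase of [IN], obtained here without assuming a strong short-range interaction.

We do not prove the essential singularities predicted in [Ko], nor the uniqueness of the DLR solution for $\theta<\theta_c$. The proof relies on the Lee–Yang and GHS theorems, so it does not cover general double wells or Potts models.

### 1.2 Discussion of the ideas of the proofs

Write $K=2\alpha M^{*2}$, with $\alpha=\theta$ for the Ising chain. The new point is that $K>1$ implies that $\theta$ is strictly above $\theta_c$. We deduce this from Theorem 3.1, which says that a long enough plateau of the curve $h\mapsto M_L(\theta,h)$, at a height where $K>1$, forces long-range order. Such a plateau survives a small decrease of $\theta$.

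**Removing the long-range interaction.** Remove the inverse-square couplings of length larger than $\ell$. By the GHS inequality, an external field of order $1/\ell$ makes up for them, so the depleted system keeps the plateau for fields $h=t/\ell$ with $t$ large. By the Lee–Yang theorem, its magnetization is analytic in $t$. The plateau therefore extends to arbitrarily small $t$. This frees the long couplings for later use, without any increase of $\theta$. The mean-field comparison is classical (see [ABF]). We have not seen it combined with analytic continuation in this way.

**Ordered boxes.** We put back finitely many scales of the removed couplings. The inequalities of Jensen and Griffiths then show that any $q$ disjoint boxes are all disordered with probability at most $p^q$, where $p$ is as small as we wish. This replaces independence, and we never have to cut the short-range couplings.

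**Renormalization.** The remaining couplings are used in a multiscale argument for the random-cluster representation. It follows the scheme of [NS, IN], with overlapping boxes as in [DGT].

**The opposite inequality.** For (1.1) we prove $K\ge1$ by Thouless's energy–entropy argument, in the spirit of Simon and Sokal [SS].

## 2 Notation and basic definitions

A number is *dyadic* if it is an integer power of two. A *block* of length $r$ is an interval $[jr,(j+1)r)$ with $j\in\mathbb Z$.

**Ising circles.** Let $\varepsilon<L$ be dyadic. An *Ising circle* has $N$ spins $\sigma_a=\pm1$ at each point of $\varepsilon\mathbb Z/L\mathbb Z$, a weight $w>0$, and couplings $J_{ab}\ge0$. The couplings are invariant under translations and under permutations of the spins at a point.

We write $\xi_a$ for the position of $a$ and $d(a,b)$ for the distance on $\mathbb T_L$. We set

$$\varphi(f)=w\sum_a\sigma_af(\xi_a),\qquad s_I=\varphi(\mathbb 1_I)/|I| .$$

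The measure $\langle\cdot\rangle_{J,h}$ has weight $\exp\big(\sum_{\{a,b\}}J_{ab}\sigma_a\sigma_b+h\varphi(1)\big)$, and $\langle\cdot\rangle_J:=\langle\cdot\rangle_{J,0}$. The magnetization is $M_J(h):=\langle\varphi(1)\rangle_{J,h}/L$. We use the same notation for expectations when the couplings are not invariant.

**Classical results.** We use the following facts about finite Ising ferromagnets.

- **Griffiths** [FV]. In nonnegative fields, $\langle\sigma_A\rangle\ge0$ and $\langle\sigma_A\sigma_B\rangle\ge\langle\sigma_A\rangle\langle\sigma_B\rangle$. Hence correlations increase with the couplings and the fields.
- **GHS** [GHS]. In nonnegative fields, $\langle\sigma_o;\sigma_a\sigma_b\rangle\le\langle\sigma_a\rangle\langle\sigma_o;\sigma_b\rangle+\langle\sigma_b\rangle\langle\sigma_o;\sigma_a\rangle$, where the semicolon denotes a covariance.
- **Lee–Yang** [LY]. The zeros of $h\mapsto\langle e^{h\varphi(1)}\rangle_J$ are purely imaginary. By the product formula for this function, $M_J$ is holomorphic with positive real part on $\{\operatorname{Re}h>0\}$.
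- **Random clusters** [Gr]. The random-cluster measure gives to an edge configuration the weight $2^{\#\text{clusters}}\prod_{e\text{ open}}(e^{2J_e}-1)$. Independent uniform signs on its clusters produce $\langle\cdot\rangle_J$. Its conditional law on a set of edges is stochastically increasing in the state of the other edges. Parallel edges are allowed, and their couplings add.

**Lemma 2.1.** *Consider an Ising circle, and let $h>0$.*

*(a) Let $0\le U\le J$ be invariant, and set $\|U\|:=\frac{\varepsilon}{Nw^2}\sum_bU_{ab}$. Then*

$$M_J(h)\le M_{J-U}\big(h+\|U\|M_J(h)\big).$$

*(b) If $0\le\tilde J\le J$, $h'\ge0$ and $|f|\le h$, then*

$$\langle e^{\varphi(f)}\rangle_{\tilde J,h'}\le\exp\Big(M_J(h+h')\,\varepsilon\sum_\xi|f(\xi)|\Big).$$

*(c) For every block $Q$ of dyadic length between $\varepsilon$ and $L$,*

$$M_J(h)\ge\langle|s_Q|\rangle_J-\frac{\log2}{h|Q|}.$$

*Proof.* (a) Let $M^t=M_{J-U+tU}$. Since $\langle\sigma_b\rangle=\varepsilon M^t/(Nw)$, the GHS inequality gives $\partial_tM^t\le\|U\|M^t\partial_hM^t$. The inverse function $h^t(m)$ therefore satisfies $\partial_th^t(m)\ge-\|U\|m$. Integrate over $t\in[0,1]$.

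(b) Expanding the exponential, the first Griffiths inequality allows us to replace $f$ by $|f|$. By convexity, $\log\langle e^{\varphi(|f|)}\rangle$ is at most the mean of $\varphi(|f|)$ in the field $h'+|f|$. Now use the monotonicity in the couplings and the field.

(c) Cut the circle into the blocks $Q'$ of length $|Q|$, and sum over their signs. As in (b), this gives

$$\Big\langle\exp\Big(h|Q|\sum_{Q'}|s_{Q'}|\Big)\Big\rangle_J\le2^{L/|Q|}\langle e^{h\varphi(1)}\rangle_J\le2^{L/|Q|}e^{hLM_J(h)}.$$

Apply Jensen's inequality to the left-hand side. ∎

# Part I. A criterion for long-range order

## 3 Consequences of a plateau

**Theorem 3.1.** *For every $K>1$ there is $\eta\in(0,1)$ with the following property. Let $m>0$, and let $\ell\ge\varepsilon$ be dyadic. Suppose that an Ising circle satisfies*

$$J_{ab}\ge\frac{K\,w^2}{2m^2\,d(a,b)^2}\qquad\text{whenever }d(a,b)>\ell,\tag{3.1}$$

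$$M_J\Big(\frac1{m\ell}\Big)\ge(1-\eta)m,\qquad M_J\Big(\frac1{\eta m\ell}\Big)\le(1+\eta)m.\tag{3.2}$$

*Then $M_J(h)\ge m/4$ for every $h>0$, provided that $L\ge L_0(K,m,\ell,h)$.*

The constants do not depend on $\varepsilon$, $N$, $w$ or the short-range couplings.

Dividing lengths by $\ell$ and $w$ by $m\ell$, we may assume $m=\ell=1$. We do so in Sections 3 and 4, where (3.1) and (3.2) are in force. Set

$$U_{ab}:=\frac K2\,\frac{w^2}{d(a,b)^2}\,\mathbb 1_{\{d(a,b)>1\}} .$$

Then $U\le J$ and $\|U\|\le K$.

### 3.1 Removing the long-range interaction

**Lemma 3.2.** *For every $\zeta\in(0,1)$, if $\eta$ is small enough in terms of $K$ and $\zeta$, then $M_{J-U}(\zeta)\ge1-\zeta$.*

*Proof.* Let $1/\eta\ge2K+2$ and $h\in[2K+1,2K+2]$. By Lemma 2.1(a) and the Griffiths inequalities,

$$1-\eta\le M_J(1)\le M_{J-U}(1+2K)\le M_{J-U}(h)\le M_J(1/\eta)\le1+\eta .$$

By the Lee–Yang theorem, $(M_{J-U}-1)/(M_{J-U}+1)$ is holomorphic and bounded by $1$ on the right half-plane. We have just seen that its modulus is at most $\eta$ on a fixed segment. By Vitali's theorem, any sequence of such functions with $\eta\to0$ tends to zero at the point $\zeta$. This proves the lemma by contradiction. ∎

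### 3.2 Ordered boxes

Let $k\ge8$ be dyadic and let $L\ge8k$. A *cell* is a block of length $k$, and a *box* is the union of two adjacent cells. Given $\delta\in(0,\frac14]$, a box $Q\cup Q'$ is *ordered* if $s_Q$ and $s_{Q'}$ both lie in $[1-\delta,1+\delta]$, or both lie in $[-1-\delta,-1+\delta]$.

We split the couplings as $J=J^0+U^{\rm long}$, where $U^{\rm long}:=U\,\mathbb 1_{\{d>2k\}}$.

**Proposition 3.3.** *For all $\delta\in(0,\frac14]$ and $p>0$ there are $k$ and $\eta$, depending only on $K,\delta,p$, with the following property. Under $\langle\cdot\rangle_{J^0}$, any $q$ disjoint boxes are all disordered with probability at most $p^q$.*

*Proof.* *Step 1: a multiscale energy.* For a box $B$ let

$$\mathcal E_B:=\sum_{r=1,2,4,\dots,k/4}\ \sum_{\{I,I'\}}s_Is_{I'} .$$

The inner sum runs over the pairs of blocks of length $r$ in $B$ whose indices differ by $2$ or $3$. Let $n_k$ be the total number of terms, and let $\mathcal E:=\sum_B\mathcal E_B$.

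We regard $\mathcal E$ as a ferromagnetic pair interaction. A pair $a,b$ appears at scale $r$ only if $r<d(a,b)<4r$. It thus appears at no more than two scales, and in no more than two boxes. Its coupling in $\mathcal E$ is therefore at most $64w^2/d(a,b)^2$, and it vanishes unless $1<d(a,b)<k$. With $c:=K/256$, we get

$$J^1+c\,\mathcal E\le J^0,\qquad\text{where }J^1:=J-U+c\,\mathcal E .\tag{3.3}$$

*Step 2: the mean energy in zero field.* Let $\zeta$ be as in Lemma 3.2. The relative entropy of $\langle\cdot\rangle_{J-U,\zeta}$ with respect to $\langle\cdot\rangle_{J-U}$ is at most $\zeta LM_{J-U}(\zeta)\le2\zeta L$. By convexity and the Gibbs variational inequality,

$$c\langle\mathcal E\rangle_{J^1}\ge\log\langle e^{c\mathcal E}\rangle_{J-U}\ge c\langle\mathcal E\rangle_{J-U,\zeta}-2\zeta L .$$

By Griffiths and Lemma 3.2, $\langle s_Is_{I'}\rangle_{J-U,\zeta}\ge(1-\zeta)^2$. There are $L/k$ boxes, and $J^1$ is invariant under translation by $k$. Hence, if $\zeta$ is small enough in terms of $k$,

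$$\langle\mathcal E_B\rangle_{J^1}\ge n_k(1-\zeta)^2-2\zeta k/c\ge n_k-1 .$$

*Step 3: an exponential estimate.* Let $A$ be a set of boxes. Put $\mathcal E_A=\sum_{B\in A}\mathcal E_B$ and $J'=J^0-c\,\mathcal E_A$. By (3.3), $J'\ge J^1$. The inequalities of Jensen and Griffiths give

$$\langle e^{-c\mathcal E_A}\rangle_{J^0}=\frac1{\langle e^{c\mathcal E_A}\rangle_{J'}}\le e^{-c\langle\mathcal E_A\rangle_{J'}}\le e^{-c(n_k-1)|A|}.\tag{3.4}$$

*Step 4: conclusion.* Choose $\tau\in(0,\delta]$ with $n_k(1+\tau)^2\le n_k+1$. A disordered box is of type I if it contains a unit block $I$ with $|s_I|>1+\tau$. Otherwise it is of type II.

Apply Lemma 2.1(b) with $h=1/\eta$, and sum over the choices of unit blocks and signs. This shows that $q$ given disjoint boxes are all of type I with probability at most $p_1^q$, where $p_1:=4ke^{1-\tau/\eta}$.

In a box of type II, every scale $r$ has a pair with $s_Is_{I'}\le(1-\delta)(1+\tau)$. Indeed, steps of size $2$ and $3$ connect all the blocks of that scale. If no such pair existed, all these blocks would have the same sign and $1-\delta<|s_I|\le1+\tau$, and the box would be ordered. Since there are $\log_2k-1$ scales,

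$$\mathcal E_B\le n_k+1-\delta(\log_2k-1).$$

By (3.4) and Markov's inequality, $q$ given boxes are all of type II with probability at most $p_2^q$, where $p_2:=\exp\big(2c-c\delta(\log_2k-1)\big)$.

Among $q$ disordered boxes, at least half have the same type. When $p_1,p_2\le1$, the required probability is therefore at most $2^q\max\{p_1,p_2\}^{q/2}$. Choose first $k$, then $\tau$ and $\zeta$, and finally $\eta$. ∎

## 4 Renormalization

### 4.1 From spins to clusters

Let $\omega_0$ be the random-cluster configuration with couplings $J^0$. The *weight* of a set of spins is $w$ times its cardinality. The *core* of a cell is the heaviest intersection of that cell with a cluster of $\omega_0$, ties being broken by a fixed rule. A core is *heavy* if its weight is at least $(1-\delta)k$.

A box is *good* if its two cores are heavy and lie in the same cluster. Otherwise it is *bad*.

**Lemma 4.1.** *In the setting of Proposition 3.3, any $q$ disjoint boxes are all bad with probability at most $(16p^{1/8})^q$.*

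*Proof.* We first show that a box $Q\cup Q'$ is good whenever its conditional probability of being ordered, given $\omega_0$, exceeds $\frac34$.

Write $s_Q=\sum_Cv_C\varsigma_C$, where the $\varsigma_C$ are the independent signs of the clusters and $v_Ck$ is the weight of $C\cap Q$. Then

$$\prod_C\cos(\pi v_C)=\mathbb E[\cos(\pi s_Q)\mid\omega_0]\le-\tfrac34\cos\tfrac\pi4+\tfrac14<0 .$$

Hence the cluster $C$ containing the core of $Q$ has $v_C>\frac12$.

The box is ordered with conditional probability larger than $\frac12$. So some choice of signs makes it ordered both before and after $\varsigma_C$ is flipped. This flip moves $s_Q$ by more than $2\delta$. It must therefore change the signs of both $s_Q$ and $s_{Q'}$. It follows that $C$ has weight at least $(1-\delta)k$ in each cell. The same holds for the cluster $C'$ containing the core of $Q'$.

Suppose that $C\ne C'$, and fix all the other signs. The choices $\varsigma_C=\varsigma_{C'}=1$ and $\varsigma_C=\varsigma_{C'}=-1$ give values of $s_Q$ that differ by at least $4(1-\delta)>2(1+\delta)$. They cannot both give an ordered box, so the conditional probability is at most $\frac34$. This contradiction shows that the box is good.

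Now suppose that the $q$ boxes are all bad. Given $\omega_0$, the mean number of disordered ones is at least $q/4$. With conditional probability at least $\frac18$, at least $q/8$ of them are then disordered. By Proposition 3.3, the probability to be estimated is at most $8\cdot2^qp^{q/8}$. ∎

### 4.2 A combinatorial lemma

**Lemma 4.2.** *Color an interval of $\mathbb Z$ with two colors, each used at least $2a$ times, where $a\ge1$ is an integer. Then*

$$\sum_{\{i,i'\}\text{ of different colors}}\frac1{(|i-i'|+1)^2}\ge\log a-2 .$$

*Proof.* We claim that, if each color is used at least $2r$ times, there are at least $r(r+1)/2$ two-colored pairs at distance at most $r$. We argue by induction, the case $r=0$ being trivial.

Both colors remain after we discard the first and the last $r-1$ points. So there are neighbors $i,i+1$ of different colors such that the window $\{i-r+1,\dots,i+r\}$ lies in the interval. One color fills at least $r$ points of this window. Hence $i$ or $i+1$ belongs to at least $r$ two-colored pairs at distance at most $r$.

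Delete that point and close the gap. Pairs that are now at distance at most $r-1$ were at distance at most $r$ before. The induction hypothesis proves the claim.

By summation by parts, the sum in the statement is at least $\sum_{r\le a}r/(r+1)^2\ge\log a-2$. ∎

### 4.3 Proof of Theorem 3.1

*Parameters.* Fix $\delta\in(0,\frac14]$, $\gamma\in(0,1)$ and $n\in\mathbb N$ such that

$$K_1:=K(1-\delta)^4>1,\qquad K_1(1-\gamma)\ge1+4\gamma,\qquad2\gamma n\ge1+4\gamma .$$

For a large dyadic number $C_0$, set

$$C_j=2^jC_0,\qquad a_j=\lceil C_j^{1-\gamma}\rceil,\qquad u_j=C_j^{-1-2\gamma},\qquad\delta_j=\sum_{i<j}\frac{2a_i+2n+1}{C_i}.$$

We take $C_0$ so large that $\delta_j\le\delta$, $u_j\le\frac19$ and $2C_j\ge6a_j+2n+1$ for all $j$. One more condition on $C_0$, depending only on $K,\gamma,n$, appears below. We then take $k$ and $\eta$ from Proposition 3.3, with $16p^{1/8}=u_0$. Let $R_0=k$ and $R_{j+1}=C_jR_j$.

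*The process.* Represent $J$ by two families of parallel edges, with couplings $J^0$ and $U^{\rm long}$. Sample $\omega_0$ as in Section 4.1. Then sample the long edges from their conditional random-cluster law given $\omega_0$. By monotonicity, the resulting law $\mathbb P$ is stochastically dominated by the random-cluster measure of $J$. Let $\omega_j$ consist of $\omega_0$ and the open long edges of length at most $2R_j$.

A *$j$-cell* is a block of length $R_j$, and a *$j$-box* is the union of two adjacent $j$-cells. A $j$-box is *good* if a single cluster of $\omega_j$ contains, in each of its two $j$-cells, heavy cores of at least a fraction $1-\delta_j$ of the $0$-cells. Since $1-\delta_j>\frac12$, this cluster is unique. For the same reason, two good $j$-boxes sharing a $j$-cell have the same cluster.

**Claim.** *If $L\ge8R_j$, any $q$ disjoint $j$-boxes are all bad with $\mathbb P$-probability at most $u_j^q$.*

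For $j=0$ this is Lemma 4.1. Assume the claim for $j$, and let $B$ be a $(j+1)$-box. It consists of $2C_j$ consecutive $j$-cells.

*Many bad sub-boxes.* Call $B$ *crowded* if more than $2n$ of its $j$-boxes are bad. It then contains $n$ disjoint bad $j$-boxes. By the induction hypothesis, $q$ disjoint $(j+1)$-boxes are all crowded with probability at most $(2C_ju_j)^{nq}$.

*Few bad sub-boxes.* Condition on $\omega_j$, and suppose that $B$ is not crowded. Call a $j$-cell *regular* if it belongs to a good $j$-box of $B$. At most $2n+1$ cells are irregular. The regular cells form at most $2n+1$ runs, consecutive cells of a run forming a good $j$-box. Each run has a single $\omega_j$-cluster.

For a regular cell $Q$, let $S_Q$ be the union of the heavy cores in $Q$ that belong to this cluster. Its weight is at least $(1-\delta)^2R_j$.

Suppose that one $\omega_{j+1}$-cluster contains $S_Q$ for all but at most $2a_j$ regular cells. Then $B$ is good, by the definition of $\delta_{j+1}$. Hence, if $B$ is bad, the runs can be given two colors so that each color has at least $2a_j$ cells and $\omega_{j+1}$ does not connect sets $S_Q$ of different colors. To see this, group the runs by $\omega_{j+1}$-cluster. If the largest group has at least $2a_j$ cells, give it one color. Otherwise, add groups until $2a_j$ cells are reached; enough cells remain because there are at least $6a_j$ regular ones.

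There are at most $2^{2n+1}$ colorings of the runs. Fix one in which each color has at least $2a_j$ cells. Let $F$ be the set of long edges joining $S_Q$ to $S_{Q'}$, where $Q,Q'$ have different colors and their indices $i,i'$ satisfy $|i-i'|\ge3$. These edges have length in $(2R_j,2R_{j+1}]$, so they have not been revealed. Moreover,

$$2\sum_{e\in F}U_e\ge K_1\sum_{\{Q,Q'\}}\frac1{(|i-i'|+1)^2}\ge K_1(\log a_j-6n-4).$$

For the last inequality, color the irregular cells arbitrarily and apply Lemma 4.2. The pairs containing a given irregular cell contribute less than $2$. A two-colored pair of regular cells with $|i-i'|\le2$ straddles a bad $j$-box, and each bad $j$-box accounts for at most three such pairs.

The edges of $F$ join at most $2n+1$ clusters, so opening some of them lowers the number of clusters by at most $2n$. Given all the other edges, $F$ is therefore entirely closed with probability at most $2^{2n}\exp(-2\sum_{e\in F}U_e)$.

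Summing over the colorings gives the bound $Aa_j^{-K_1}$, where $A$ depends only on $n$ and $K$. The sets $F$ of disjoint boxes are disjoint, so these conditional bounds multiply.

*End of the induction.* We sum over the subfamily of crowded boxes. This shows that $q$ disjoint $(j+1)$-boxes are all bad with probability at most

$$\big[(2C_ju_j)^n+Aa_j^{-K_1}\big]^q\le\big[(2^n+A)C_j^{-1-4\gamma}\big]^q\le u_{j+1}^q,$$

provided that $C_0$ is large enough. The claim is proved.

*Conclusion.* Let $Q$ be a $j$-cell. With probability at least $1-u_j$, some cluster has weight at least $(1-\delta)^2|Q|$ in $Q$. This event is increasing, so the same bound holds for the random-cluster measure of $J$. Averaging over the signs of the other clusters, we get

$$\langle|s_Q|\rangle_J\ge(1-u_j)(1-\delta)^2\ge\tfrac12 .$$

Given $h>0$, choose $j$ with $hR_j\ge4\log2$, and let $L_0=8R_j$. Lemma 2.1(c) gives $M_J(h)\ge\frac14$. ∎

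# Part II. Main results

## 5 Approximation and a priori estimates

In Sections 5 and 6 we consider equation (1.1) under (A1) and (A2).

### 5.1 Lattice approximation

For dyadic $\varepsilon<1\le L$, and for $L$-periodic functions on $\varepsilon\mathbb Z$, let

$$H_\varepsilon f(\xi)=-\beta_0\Delta_\varepsilon f(\xi)+\varepsilon\sum_{z\in\varepsilon\mathbb Z\setminus\{0\}}\bar\beta(z)\big(f(\xi)-f(\xi+z)\big).$$

Let $\nu^\varepsilon_{L,h}\propto e^{-S(\varphi)}\mathrm d\varphi$, where

$$S(\varphi)=\varepsilon\sum_\xi\Big[\frac12\varphi H_\varepsilon\varphi+\frac g4\varphi^4-\frac\theta2\varphi^2-h\varphi\Big].$$

We identify lattice fields with their piecewise linear interpolations.

The symbol of $H_\varepsilon$ converges pointwise to that of $H^\beta$, and it is at least $4\beta_0p^2/\pi^2$ at momentum $|p|\le\pi/\varepsilon$. Hence the Gaussian measures $\mu^\varepsilon_{\rm free}$ with covariance $(H_\varepsilon+1)^{-1}$ converge to $\mu_{\rm free}$ in $C(\mathbb T_L)$. The potential is continuous and bounded from below. Therefore $\nu^\varepsilon_{L,h}\to\nu_{L,h}$, and the magnetizations converge locally uniformly in $h$.

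By the theorem of Simon and Griffiths [SG], $\nu^\varepsilon_{L,h}$ is in turn a limit of Ising circles as $N\to\infty$, with convergence of the moments and of the exponential moments of the field. In this approximation $\varphi(\xi)=c_N\sum_{\xi_a=\xi}\sigma_a$ and $w=\varepsilon c_N$. Spins at different points satisfy $J_{ab}\ge w^2\bar\beta(d(a,b))$. Lowering $\theta$ by $t$ lowers the couplings inside each point by some $U$ with $\|U\|\le t$.

Consequently, the Griffiths inequalities and Lemma 2.1 hold for $\nu^\varepsilon_{L,h}$ and $\nu_{L,h}$. Theorem 3.1 also holds for $\nu_{L,h}$, if the inequalities in (3.2) are strict and (3.1) is replaced by $\bar\beta(z)\ge K/(2m^2z^2)$ for $|z|>\ell$.

**Lemma 5.1.** *The following bounds hold under $\nu^\varepsilon_{L,h}$, at lattice points, uniformly in $\varepsilon$ and $L$.*

*(i) The magnetization $M$ satisfies $gM^3-\theta M\le h$.*

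*(ii) $\langle e^{t(\varphi(\xi)-\varphi(\xi'))}\rangle\le e^{t^2|\xi-\xi'|/(2\beta_0)}$ for all $t\in\mathbb R$.*

*(iii) Every moment of $\varphi(0)$ is bounded, locally uniformly in $(\theta,h)$.*

*(iv) If $h=0$ and $\theta=gv^2$ with $v\ge1$, then $\langle(\varphi(0)^2-v^2)^2\rangle\le Cv^2$.*

*Proof.* (i) Integration by parts gives $g\langle\varphi(0)^3\rangle-\theta M=h$. By Griffiths, $\langle\varphi(0)^3\rangle\ge M^3$.

(ii) By (A1), the interaction is reflection positive. Gaussian domination [FILS] then gives $\langle e^{(\varphi,f)}\rangle\le e^{(f,H_\varepsilon^{-1}f)/2}$ for every $f$ of mean zero. It remains to use $H_\varepsilon\ge-\beta_0\Delta_\varepsilon$.

(iii) By (i) and Lemma 2.1(b), $\int_0^1\varphi$ has bounded exponential moments. Combine this with (ii).

(iv) Write the measure as $Z^{-1}e^{-\int W(\varphi)}\mu^\varepsilon_{\rm free}$, with $W(t)=\frac g4(t^2-v^2)^2-\frac12t^2$. Its relative entropy with respect to $\mu^\varepsilon_{\rm free}$ is nonnegative, so $L\langle W(\varphi(0))\rangle\le-\log Z$. Use the translate of $\mu^\varepsilon_{\rm free}$ by the constant $v$ as a trial measure in the Gibbs variational inequality. This gives $-\log Z\le CLv^2$. Finally, $W(t)\ge\frac g8(t^2-v^2)^2-Cv^2$. ∎

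### 5.2 Reversible measures

We use the following part of the main theorem of [BDV] (Theorem 1.1 there, in the full form given in their Section 9). Let $\nu$ be a probability measure on $C(\mathbb R)$ such that $\sup_\xi\nu(\varphi(\xi)^6)<\infty$. Suppose that

$$\int(\delta_\varphi F,f)\,\mathrm d\nu=\int F\,\big[(\varphi,H^\beta f)+(g\varphi^3-\theta\varphi,f)\big]\,\mathrm d\nu\tag{5.1}$$

for all smooth bounded cylinder functions $F$ and all $f\in C_c^\infty(\mathbb R)$. Then $\nu$ is reversible for (1.1) and solves the DLR equations.

**Proposition 5.2.** *For every $\theta$ there are $h_j\to0$, $L_j\to\infty$ and $\varepsilon_j\to0$ such that $\nu_j:=\nu^{\varepsilon_j}_{L_j,h_j}$ converges weakly in $C(\mathbb R)$ to a measure $\nu^+$. This measure is translation invariant, reversible, and solves the DLR equations. Moreover, $\frac1r\int_0^{r}\varphi\to M^*(\theta)$ as $r\to\pm\infty$, $\nu^+$-almost surely.*

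*Proof.* Choose $h_j\to0$ and $L_j\to\infty$ with $M_{L_j}(\theta,h_j)\to M^*(\theta)$. Choose $\varepsilon_j\to0$ so that the lattice magnetization is within $1/j$ of $M_{L_j}(\theta,\cdot)$ on $[0,1]$.

By Lemma 5.1(ii) and (iii), the sequence $\nu_j$ is tight. Pass to a convergent subsequence. Its limit $\nu^+$ is translation invariant, has moments of all orders, and has mean $M^*(\theta)$.

The lattice integration by parts formula converges to (5.1). Indeed, the moments are uniformly bounded, and $H_\varepsilon f\to H^\beta f$ locally uniformly, with a uniform bound $C(1+|\xi|)^{-2}$.

By Lemma 2.1(b), for $0<h<\frac12$,

$$\nu^+\big(e^{h\int_0^r\varphi}\big)\le\exp\Big(hr\limsup_LM_L(\theta,2h)\Big).$$

Letting $r\to\infty$ and then $h\to0$, we see that the almost sure limit of $\frac1r\int_0^r\varphi$ is at most $M^*(\theta)$. By the ergodic theorem its mean equals $M^*(\theta)$. It is therefore almost surely equal to $M^*(\theta)$. ∎

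We let $\nu^-$ be the image of $\nu^+$ under $\varphi\mapsto-\varphi$.

## 6 The Thouless inequality

For the Ising chain, results of the following type are due to [ACCN] and [IN].

**Proposition 6.1.** *Suppose that $M:=M^*(\theta)>0$, and let $K=2\alpha M^2$. Then, as $n\to\infty$,*

$$\nu^+\Big(\int_0^n\varphi\le0\Big)\ge n^{-2(K-1)-o(1)} .$$

*In particular, $K\ge1$.*

*Proof.* *Step 1: a flip.* Take integers $a\in(0,n]$ and $b\in(2n,3n]$, and let $j$ be large. On the circle $\mathbb T_{L_j}$, define

$$T_{a,b}\varphi(\xi)=\begin{cases}-\varphi(\xi),&\xi\in[a,b],\\ \varphi(\xi)-2\varphi(a)(\xi-a+1),&\xi\in[a-1,a],\\ \varphi(\xi)-2\varphi(b)(b+1-\xi),&\xi\in[b,b+1],\\ \varphi(\xi),&\text{otherwise.}\end{cases}$$

This is a linear involution of the lattice fields, so it preserves Lebesgue measure. Let $\Delta=S\circ T_{a,b}-S$. For every event $A$ of positive probability, Jensen's inequality gives

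$$\nu_j(T_{a,b}A)=\int_Ae^{-\Delta}\,\mathrm d\nu_j\ge\nu_j(A)\exp\big(-\nu_j(\Delta\mid A)\big).\tag{6.1}$$

*Step 2: its cost.* In this step integrals stand for lattice sums, and $\bar\beta$ stands for its periodization, which is at most $C/d^2$ at distance $d$. We claim that $\Delta=\Delta_0+\Delta_1$, where

$$\Delta_0=2\int_{\xi\notin[a-1,b+1]}\int_{\xi'\in[a,b]}\bar\beta(\xi-\xi')\varphi(\xi)\varphi(\xi'),\qquad\nu_j(|\Delta_1|)\le C(1+nh_j).$$

The gradient term changes by $2\beta_0[\varphi(a)\varphi(a-1)+\varphi(b)\varphi(b+1)]$. The even part of the potential changes only on the two unit collars, and the external field contributes $O(nh_j)$.

For the nonlocal term $\frac14\iint\bar\beta\,(\varphi(\xi)-\varphi(\xi'))^2$, we use Lemma 5.1. The mean square increments of $\varphi$ and of $T_{a,b}\varphi$ over a distance $d\le1$ are $O(d)$. The pairs of points fall into four classes.

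- Pairs inside $[a,b]$ do not change, and neither do pairs outside $[a-1,b+1]$.
- For pairs outside $[a,b]$ with a point in a collar, the change comes from adding a Lipschitz function. Its mean absolute value is $O(\min\{d^{3/2},1\})$, which is integrable against $d^{-2}$.
- Pairs with one point in a collar and one in $[a,b]$ contribute at most $C\int_0^1d\cdot d\cdot d^{-2}\,\mathrm dd+C\int_1^\infty d^{-2}\,\mathrm dd$ in mean.
- The remaining pairs give exactly $\Delta_0$.

This proves the claim. By the fourth moment bound, $\|\Delta_0\|_{L^2(\nu_j)}\le C\log n$.

Let $G(r)=\nu^+(\varphi(0)\varphi(r))$. By Proposition 5.2 and the mean ergodic theorem, the bounded function $G$ converges to $M^2$ in the Cesàro sense. Hence, uniformly in $a$ and $b$,

$$\limsup_j\nu_j(\Delta_0)\le4\int_1^nr\,\bar\beta(r)G(r)\,\mathrm dr+C=(2K+o(1))\log n .$$

*Step 3: disjoint images.* Fix $\delta\in(0,\frac12)$. For an integer $R$, let $A_{a,b}$ be the open event on which the following three conditions hold.

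- For all integers $r\in[R,n]$, the integral of $\varphi$ over each of $[a-r,a]$, $[a,a+r]$, $[b-r,b]$ and $[b,b+r]$ exceeds $rM/2$.
- $|\varphi(a)|$ and $|\varphi(b)|$ are less than $RM/2$.
- $\int_n^{2n}\varphi>0$.

By the almost sure convergence in Proposition 5.2, we can fix $R$ so that $\nu^+(A_{a,b})>1-\delta^2$ for all $a,b$ and all large $n$. By (6.1), Step 2 and the Cauchy–Schwarz inequality,

$$\liminf_j\nu_j(T_{a,b}A_{a,b})\ge n^{-2K-C\delta-o(1)} .$$

Now restrict $a$ and $b$ to multiples of $R$. The sets $T_{a,b}A_{a,b}$ are then pairwise disjoint. Indeed, suppose that $\psi=T_{a,b}\varphi=T_{a',b'}\varphi'$, with $\varphi\in A_{a,b}$, $\varphi'\in A_{a',b'}$ and $a<a'$. Then

$$\int_a^{a'}\psi=-\int_a^{a'}\varphi<0\qquad\text{and}\qquad\int_a^{a'}\psi=\int_a^{a'}\varphi'-\varphi'(a')>0,$$

which is impossible. The case $b\ne b'$ is symmetric.

There are at least $\lfloor n/R\rfloor^2$ of these sets, and all of them lie in the closed set $\{\int_n^{2n}\varphi\le0\}$. Let $j\to\infty$. Since $\delta$ is arbitrary, translation invariance gives the result. ∎

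## 7 Proofs of the main theorems

We treat the two models together, with $\alpha=\theta$ for the Ising chain. By Lemma 2.1(a), for $t>0$ (with $t<\theta$ for the chain),

$$M_L(\theta,h)\le M_L\big(\theta-t,\ h+\kappa tM_L(\theta,h)\big).\tag{7.1}$$

Here $\kappa=1$ for (1.1), and $\kappa=2\sum_{x\ge1}J(x)$ for the chain. The function $M^*$ is nondecreasing by Griffiths. It is right-continuous by (7.1), since the magnetization is locally bounded.

**Proposition 7.1.** *In both models, if $2\alpha M^*(\theta)^2>1$, then $M^*(\theta-t)>0$ for some $t>0$.*

*Proof.* Let $m=M^*(\theta)$. Fix $K\in(1,2\alpha m^2)$, and take $\eta$ from Theorem 3.1. Choose a dyadic $\ell\ge1$ so large that (3.1) holds at $\theta-t$ for all small $t\ge0$, and

$$\limsup_LM_L\Big(\theta,\frac1{\eta m\ell}\Big)<(1+\eta)m .$$

By monotonicity, the second inequality of (3.2) holds strictly at $\theta-t$ for all large $L$.

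Let $h=1/(2m\ell)$, and take a small $t>0$ with $2\kappa tm\le h$. For infinitely many $L$ we have $(1-\eta)m<M_L(\theta,h)<2m$. For these $L$, inequality (7.1) gives

$$M_L\Big(\theta-t,\frac1{m\ell}\Big)\ge M_L(\theta,h)>(1-\eta)m .$$

Theorem 3.1 applies along this sequence of circles, and it yields $M^*(\theta-t)\ge m/4$. ∎

*Proof of Theorem 1.2.* By [FS] and the Griffiths inequalities, $\theta_c<\infty$. By [ACCN], $2\theta M^*(\theta)^2\ge1$ for every $\theta>\theta_c$. In particular $\theta_c\ge\frac12$, and right-continuity gives $2\theta_cM^*(\theta_c)^2\ge1$. A strict inequality would contradict Proposition 7.1. ∎

*Proof of Theorem 1.1.* We first show that $\theta_c<\infty$. Let $\theta=gv^2$ with $v$ large. We apply Theorem 3.1 with $K=2$, $m=v$ and $\ell=1$.

Condition (3.1) holds for large $v$, because $\inf_{|z|\ge1}z^2\bar\beta(z)>0$. By Lemma 5.1(i), $M_L(\theta,1/(\eta v))<(1+\eta)v$ for large $v$.

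For the remaining condition, fix a dyadic $R\ge2(\log2)/\eta$. In zero field, Lemma 5.1(iv) gives $\langle|\varphi(0)|\rangle\ge v-C$. Lemma 5.1(ii) then gives $\langle|s_{[0,R)}|\rangle\ge v-C\sqrt R$. By Lemma 2.1(c),

$$M_L(\theta,1/v)\ge v-C\sqrt R-\eta v/2>(1-\eta)v$$

for all $L\ge R$, provided that $v$ is large. Hence $M^*(\theta)\ge v/4$, and $\theta_c<\infty$.

If $\theta>\theta_c$, Proposition 6.1 gives $2\alpha M^*(\theta)^2\ge1$, while Lemma 5.1(i) gives $gM^*(\theta)^2\le\theta$. Thus $\theta_c\ge g/(2\alpha)>0$. By right-continuity, $2\alpha M^*(\theta_c)^2\ge1$. Proposition 7.1 excludes a strict inequality. The assertions about $\nu^\pm$ are contained in Proposition 5.2. ∎

*Proof of Corollary 1.3.* Let $\theta\ge\theta_c$ and $K=2\alpha M^*(\theta)^2$. By Chebyshev's inequality and Proposition 6.1,

$$\operatorname{Var}_{\nu^+}\Big(\frac1n\int_0^n\varphi\Big)\ge n^{-2(K-1)-o(1)} .$$

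The variance is also bounded in $n$. At $\theta_c$ we have $K=1$ by Theorem 1.1, which gives the first assertion.

By right-continuity, $K<\frac32$ on some interval $[\theta_c,\theta_1)$. On this interval, $F_n=\int_0^n\varphi$ satisfies $\operatorname{Var}_{\nu^+}(F_n)/n\to\infty$, so the susceptibility is infinite. Since $\|\delta_\varphi F_n\|_{L^2}^2=n$, no Poincaré inequality can hold. ∎
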